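\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LM}{LM}
\DeclareMathOperator{\MAJ}{MAJ}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openproblem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Trees determine the degree of algebraic refutations\\ of random Boolean constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the degree that Nullstellensatz and Polynomial Calculus need to refute random constraint satisfaction problems. To every field and every nontrivial Boolean constraint language we attach an exponent $\sigma$, which is defined by the ideals of tree-shaped instances and can be computed to any accuracy. We show that $n^{\sigma+\eps}$ random constraints on $n$ variables are refuted in constant degree. If $\sigma>1$, then for $\Delta n$ constraints with $1\ll\Delta\le n^{\sigma-1}$ the optimal degree in both systems is $n/\Delta^{1/(\sigma-1)+o(1)}$. In particular, Goldreich's generator with a predicate of rational degree $t$ requires polynomially large degree up to output length $n^{t-1-\eps}$. The exponent $t-1$ is best possible, and replaces the exponent of about $t/8$ obtained by Applebaum and Lovett.
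\end{abstract}

\section{Introduction}

Many algorithms for combinatorial problems write the problem as a system of polynomial equations and then search for a proof of infeasibility among polynomials of bounded degree. Linearization, the Nullstellensatz method and truncated Gr\"obner basis computations are of this kind, as is the Sum of Squares hierarchy. A search in degree $D$ on $n$ variables involves $n^{O(D)}$ monomials, so the basic question about each method is which degree it needs. Random constraint satisfaction problems are the standard test case.

Fix $r\ge2$. A \emph{language} is a set $\Gamma$ of nonempty relations $P\subseteq\{0,1\}^r$. We always assume that $\Gamma$ is \emph{nontrivial}: some relation omits $(0,\dots,0)$ and some relation omits $(1,\dots,1)$. Otherwise a constant assignment satisfies every instance. A \emph{constraint} $C$ consists of a relation $P\in\Gamma$ and a tuple $(u_1,\dots,u_r)$ of distinct variables, and it demands that $(x_{u_1},\dots,x_{u_r})\in P$. The random instance $\Phi_{n,m}$ consists of $m$ independent, uniformly chosen constraints on $n$ variables. Random negations are covered by closing $\Gamma$ under negation of coordinates. Over a field $\K$, an instance $\Phi$ becomes the system
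\begin{equation}\label{CSP}\tag{CSP}
\begin{aligned}
x_u^2-x_u&=0, &\quad&\forall u\in\{1,\dots,n\},\\
q_C(x)&=0, &&\forall C\in\Phi,
\end{aligned}
\end{equation}
where $q_C$ is the multilinear polynomial equal to $1$ on the assignments violating $C$ and to $0$ on the others.

For Sum of Squares, the trade-off between $m$ and the degree is known for every predicate, by the upper bounds of \cite{AOW15,RRS17} and the lower bound of Kothari, Mori, O'Donnell and Witmer \cite{KMOW17}. Chan, d'Orsi and Xu \cite{CdX26} recently extended it to languages without negations. For Nullstellensatz \cite{BIKPP96} and the stronger Polynomial Calculus (PC) \cite{CEI96}, no such description has been available. Over finite fields it must look different, because these systems perform Gaussian elimination.

The main known hardness criterion is due to Alekhnovich and Razborov \cite{AR03}. Let $t=t_\K(\Gamma)$ be the least degree of a nonzero multilinear polynomial that vanishes on some relation of $\Gamma$, so that $1\le t\le r$. They proved that expanding instances are hard when $t$ is large enough. Applebaum and Lovett \cite{AL18} took up the question for Goldreich's generator \cite{Gol00}, which maps $n$ bits to $m=n^s$ bits by applying a fixed nonconstant predicate $h$ to $m$ random tuples. Here $\K=\F_2$ and $\Gamma=\Gamma_h:=\{h^{-1}(0),h^{-1}(1)\}$, and $t$ is called the \emph{rational degree}, or algebraic immunity, of $h$. They modelled algebraic attacks by PC, and showed that such attacks succeed when $s>t$ and fail when $s$ is below about $t/8$. This leaves a factor of about eight in the exponent at which these instances become easy.

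In this article we determine that exponent, and the trade-off below it, for every Boolean language and every field. ``With high probability'' means with probability tending to one as $n\to\infty$.

\begin{theorem}\label{Thm:Main}
For every field $\K$ and language $\Gamma$, the number $\sigma=\sigma_\K(\Gamma)$ of Definition~\ref{Def:Sigma} lies in $[t-1,t]$ and has the following property. For every $\eps>0$ there is a constant $c_0$ such that, for all integers $m=m(n)$ and $D=D(n)$ with $c_0\le D\le n/c_0$:
\begin{enumerate}
\item[(a)] If $\sigma>1$ and $m\le D\,(n/D)^{\sigma-\eps}$, then with high probability $\Phi_{n,m}$ has no PC refutation of degree at most $D$. This remains true if an adversary chooses the relations from $\Gamma$ after seeing the tuples.
\item[(b)] If $m\ge D\,(n/D)^{\sigma+\eps}$, then with high probability $\Phi_{n,m}$ has a Nullstellensatz certificate of degree at most $D$.
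\end{enumerate}
\end{theorem}

Thus, if $\sigma>1$ and $m=\Delta n$ with $\Delta\to\infty$ and $\Delta\le n^{\sigma-1}$, the optimal degree in both proof systems is
\begin{equation}\label{Eq:Tradeoff}
n/\Delta^{1/(\sigma-1)+o(1)}.
\end{equation}
In particular, PC improves on Nullstellensatz by at most a factor $\Delta^{o(1)}$ on these instances. The definition of $\sigma$ involves only instances whose incidence graph is a tree. Trees with at most $N$ constraints determine it to within $r/(N-1)$ (Corollary~\ref{Cor:Compute}), and it need not be an integer. For Goldreich's generator we obtain the following.

\begin{corollary}\label{Cor:PRG}
Let $h$ have rational degree $t\ge2$, and let $m=\lceil n^s\rceil$ with $s>1$ fixed. Over $\F_2$, the following hold with high probability.
\begin{enumerate}
\item If $s<t-1$, then for every $y\in\{0,1\}^m$, every PC proof that $y$ is not an output of the generator has degree at least $n^{1-(s-1)/(t-2)-o(1)}$. If $s<t/2$, every such proof contains $\exp(n^{\Omega(1)})$ monomials.
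\item If $h=\MAJ_{2t-1}$ and $s>t-1$, then a random $y$ is refuted in constant degree. So the bound $t-1$ cannot be raised.
\item If $h$ is the XOR-MAJ predicate $z_1\oplus\dots\oplus z_a\oplus\MAJ_{2t-1}$ with $a\ge1$, then the optimal degree for a random $y$ is $n^{1-(s-1)/(t-1)+o(1)}$ when $s\le t$, and is constant when $s>t$.
\end{enumerate}
\end{corollary}

Our lower bound follows the plan that Romero and Tun\c{c}el \cite{RT22} used for coloring graphs of large girth, which in turn builds on \cite{Raz98,AR03}. They attach an \emph{essential} subgraph to each monomial, obtain a local dual certificate from the standard monomials of its ideal, and patch the local certificates together. The patching succeeds because a standard monomial remains standard when a forest is added to its essential subgraph.

Instances with $n^s$ constraints have many short cycles, so the added part is no longer a forest. We overcome this by writing dual certificates as polynomials supported on the solutions. In this form they can be multiplied, and they survive identifications of variables outside their leading monomial. We may therefore cut an expanding instance into trees, certify each tree separately, and glue the certificates back together. For the upper bound we show that a single tree without such a certificate leads to a refutation. Its copies make almost all monomials reducible, and a symmetry argument then yields the constant polynomial~$1$.

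\section{Notation and Preliminaries}

Write $[n]=\{1,\dots,n\}$. For a finite set $W$ of positive integers, let
\[
R_W:=\K[x_u:u\in W]/\langle x_u^2-x_u:u\in W\rangle .
\]
We identify its elements with multilinear polynomials, and also with functions $\{0,1\}^W\to\K$. The zero polynomial has degree $-\infty$. For $A\subseteq W$ put $x_A:=\prod_{u\in A}x_u$. A polynomial \emph{contains} $x_A$ if the coefficient of $x_A$ in it is nonzero.

We use the graded lexicographic order: $x_A\prec x_B$ if $|A|<|B|$, or if $|A|=|B|$ and the least element of the symmetric difference $A\triangle B$ lies in $B$. The largest monomial of $f\ne0$ is denoted by $\LM(f)$. Complementation in $W$ reverses this order. Moreover,
\begin{equation}\label{Eq:Order}
\LM(f)=x_B,\quad A\cap B=\emptyset\quad\Longrightarrow\quad \LM(x_Af)=x_{A\cup B}.
\end{equation}

\begin{definition}
Let $\cI$ be an ideal of $R_W$. A monomial $x_A$ is \textbf{irreducible} (or standard) modulo $\cI$ if it is not the leading monomial of an element of $\cI$. It is \textbf{strongly irreducible} if no element of $\cI$ of degree $|A|$ contains $x_A$.
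\end{definition}

Every $f\in R_W$ is congruent modulo $\cI$ to a unique combination of irreducible monomials, its \emph{normal form}. Taking normal forms is linear and does not increase degree.

\subsection{Constraints and Subinstance Ideals}

An \emph{instance} is a finite family $T$ of constraints, with repetitions treated as different members. Its set of variables is $V(T)$. Its \emph{incidence graph} joins each constraint to its $r$ variables. For $W\supseteq V(T)$, let $\cI_T\subseteq R_W$ be the ideal generated by the $q_C$ with $C\in T$. If an assignment $z$ violates $C$, its indicator function satisfies $\mathbf 1_z=\mathbf 1_zq_C$. Hence $\cI_T$ consists of all functions that vanish on the solutions of $T$.

We say that $p\in R_W$ is \emph{supported on $T$} if it vanishes on every assignment that is not a solution of $T$. We say that $p$ has \emph{head} $O\subseteq W$ if $\deg(p-x_O)<|O|$. The next lemma is a form of the known duality between the standard monomials of a subset of the cube and those of its complement (see, e.g., \cite{RM11}).

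\begin{lemma}\label{Lem:Dual}
Let $V(T)\subseteq W$ and $A\subseteq W$. Modulo $\cI_T\subseteq R_W$, the monomial $x_A$ is
\begin{enumerate}
\item irreducible if and only if some $p\in R_W$ supported on $T$ has $\LM(p)=x_{W\setminus A}$;
\item strongly irreducible if and only if some $p\in R_W$ supported on $T$ has head $W\setminus A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(f,p)$ be the coefficient of $x_W$ in the product $fp\in R_W$, and put $\bar x_O:=\prod_{u\in O}(x_u-1)$. The product $x_B\bar x_O$ is zero if $B$ meets $O$, and it does not contain $x_W$ unless $B\cup O=W$. So $(x_B)_B$ and $(\bar x_{W\setminus B})_B$ are dual bases, and
\begin{equation}\label{Eq:Expand}
p=\sum_{B\subseteq W}(x_B,p)\,\bar x_{W\setminus B}.
\end{equation}
The functions supported on $T$ are orthogonal to $\cI_T$. Comparing dimensions, they form its whole orthogonal complement.

The monomial $x_A$ is irreducible exactly when it lies outside $\cI_T+\operatorname{span}\{x_B:x_B\prec x_A\}$. Equivalently, some $p$ supported on $T$ has $(x_A,p)=1$ and $(x_B,p)=0$ for all $x_B\prec x_A$. Since $\bar x_O$ has head $O$ and complementation reverses the order, \eqref{Eq:Expand} shows that these equations say that $p$ has leading term $x_{W\setminus A}$. Part 2 follows in the same way, using the span of the $x_B$ with $|B|\le|A|$ and $B\ne A$.
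\end{proof}

We call such a polynomial $p$ a \textbf{dual certificate} for $x_A$. Dual certificates multiply, by the same absence of cancellation in top degree that underlies the Combinatorial Nullstellensatz \cite{Alon99}.

\begin{lemma}\label{Lem:Product}
Suppose that $p_i\in R_W$ is supported on $T_i$ and has head $O_i$, for $i\in[k]$. If the $O_i$ are pairwise disjoint subsets of $O\subseteq W$, then some $p\in R_W$ supported on $T_1\cup\dots\cup T_k$ has head $O$.
\end{lemma}

\begin{proof}
Take $p=x_{O\setminus(O_1\cup\dots\cup O_k)}\,p_1\cdots p_k$. Every term of the expansion other than $x_O$ has degree less than $|O|$.
\end{proof}

\section{Polynomial Calculus and Related Work}

A \emph{Nullstellensatz certificate} of degree at most $D$ for $\Phi$ is an identity $\sum_{C\in\Phi}g_Cq_C=1$ in $R_{[n]}$ with $\deg g_C\le D-r$. It lifts to a certificate of degree at most $D$ for \eqref{CSP} in the polynomial ring. A \emph{PC refutation} of degree at most $D$ is a sequence of elements of $R_{[n]}$ of degree at most $D$ that ends in $1$. Each element must be some $q_C$, a linear combination of two earlier elements, or a variable times an earlier element. Multilinearizing a refutation of \eqref{CSP} in the polynomial ring gives such a sequence, and a Nullstellensatz certificate gives a PC refutation of no larger degree. Any other encoding of each constraint by polynomials in its own variables is equivalent to ours in degree at most $2r$.

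We use Razborov's criterion \cite{Raz98}. Suppose that $\phi$ is a linear operator on the polynomials of degree at most $D+1$ that does not increase degree and satisfies
\begin{enumerate}
\item[(R1)] $\phi(1)=1$,
\item[(R2)] $\phi(q_C)=0$ for all $C\in\Phi$, and
\item[(R3)] $\phi(x_ux_A)=\phi(x_u\phi(x_A))$ for all $u\in[n]$ and $|A|\le D$.
\end{enumerate}
By induction, $\phi$ annihilates every line of a derivation of degree at most $D$. So no refutation of that degree exists.

Alekhnovich and Razborov \cite{AR03} construct $\phi$ by reducing each monomial modulo a small subsystem. Their method was extended in \cite{MN15}, and was combined with the ideas of \cite{RT22} to handle coloring of sparse random graphs in \cite{CdRNPR23}. Conneryd, Ghannane and Pang \cite{CGP26} used it to obtain linear degree at constant density for the so-called lax and null-constraining languages. The immunity theorem of \cite{AR03} relies on variables that occur in only one constraint of a subinstance, and it needs $t$ to exceed a multiple of the average number of other variables per constraint. We use ordinary vertex expansion instead, and lose no constant factor.

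Random CNF formulas were treated in \cite{BI10,AR03}. For clauses, a matching of constraints to variables already gives a satisfying assignment. Conneryd \cite{Con26} uses this, with a closure defined by matching deficiency, to obtain sharp bounds for random formulas of growing width. Section~\ref{Sec:Essential} is a weighted version of that closure argument. For a general relation there need not be any partial assignment that satisfies the added constraints, and Lemma~\ref{Lem:Core} takes its place.

As for upper bounds, subexponential attacks on local generators were given by Couteau et al.\ \cite{CDM18} and by \"Unal \cite{Una23}. For generators of polynomial degree $d$, the attack in \cite{Una23} has the shape of \eqref{Eq:Tradeoff} with $d$ in place of $\sigma$. The upper bound in \cite{Con26} makes every monomial of a given degree reducible by means of clauses and resolvents. In our setting copies of a tree are only guaranteed to reach most monomials, and Section~\ref{Sec:Upper} shows that this is enough.

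\section{Trees and Dual Certificates}

In this section we define $\sigma$ and show that an instance with enough expansion outside a set $B$ has a dual certificate for $x_B$. We then attach an essential subinstance to each monomial of low degree, and prove that enlarging this subinstance does not change the normal form of the monomial.

\subsection{Rooted Trees and the Exponent}

A \emph{rooted tree} is a pair $(T,B)$, where $T$ is a nonempty instance whose incidence graph is a tree, and $B$ is a possibly empty set of variables each of which occurs in exactly one constraint of $T$. Its \emph{density} is
\[
\mu(T,B):=\max_{\emptyset\ne T'\subseteq T}\left(r-\frac{|V(T')\setminus B|}{|T'|}\right)\in[0,r].
\]
The maximum is attained at a connected $T'$, and a connected $T'$ has $(r-1)|T'|+1$ variables. Therefore
\begin{equation}\label{Eq:Density}
\mu(T,B)=1+\max_{T'\text{ connected}}\frac{|V(T')\cap B|-1}{|T'|}.
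\end{equation}

\begin{definition}\label{Def:Sigma}
A rooted tree $(T,B)$ is \textbf{active} if some polynomial of degree $|B|$ in $\cI_T\subseteq R_{V(T)}$ contains $x_B$. Let $\sigma_N$ be the least density of an active rooted tree with at most $N$ constraints. The \textbf{exponent} of $\Gamma$ over $\K$ is $\sigma:=\inf_N\sigma_N$.
\end{definition}

By Lemma~\ref{Lem:Dual}, a rooted tree is inactive exactly when some polynomial supported on $T$ has head $V(T)\setminus B$.

\begin{lemma}\label{Lem:Range}
We have $t-1\le\sigma\le\sigma_1\le t$.
\end{lemma}

\begin{proof}
Take a single constraint whose ideal contains a polynomial of degree $t$, and let $x_B$ be a monomial of degree $t$ in that polynomial. This gives an active rooted tree of density $t$.

Now let $\mu(T,B)\le t-1$. Every $T'\subseteq T$ has at least $(r-t+1)|T'|$ variables outside $B$. By Hall's theorem there are pairwise disjoint sets $O_C\subseteq V(C)\setminus B$ of size $r-t+1$, one for each $C\in T$. The monomial $x_{V(C)\setminus O_C}$ has degree $t-1$, so it is strongly irreducible modulo the ideal of $C$ in $R_{V(C)}$. Hence some polynomial supported on $C$ has head $O_C$. By Lemma~\ref{Lem:Product}, $(T,B)$ is inactive.
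\end{proof}

The following examples, verified in Appendix~\ref{App}, show that both ends of this interval occur and that $\sigma$ may lie strictly inside it.

\begin{claim}\label{Cl:Examples}
Let $k\ge2$ and $a\ge1$, and consider $\Gamma_h$.
\begin{enumerate}
\item If $h=\MAJ_{2k-1}$, then $t=k$ and $\sigma=k-1$ over every field.
\item If $h=z_1\oplus\dots\oplus z_a\oplus\MAJ_{2k-1}(y_1,\dots,y_{2k-1})$, then $t=\sigma=k$ in characteristic two.
\item If $h$ is the parity of $r$ bits, then $\sigma=r/2$ in every characteristic other than two.
\end{enumerate}
\end{claim}

\subsection{Unfolding an Instance into Trees}

We need a version of Hall's theorem with a fractional demand. Results of this kind appear in \cite{BBG17,Rob20}, and we prove the form that we use. For a subgraph $F$ of an incidence graph, $V_F(T')$ denotes the set of variables adjacent in $F$ to a constraint of $T'$.

\begin{lemma}\label{Lem:Forest}
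Let $\beta>\delta>0$, and suppose that $|V(T')\setminus B|\ge\beta|T'|$ for all $T'\subseteq T$. Then the incidence graph of $T$ contains a forest $F$ that avoids $B$, has at most $1+r/\delta$ constraints in each component, and satisfies $|V_F(T')|\ge(\beta-\delta)|T'|$ for all $T'\subseteq T$.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, there are weights $w(C,u)\ge0$ on the incidences with $u\notin B$ whose sum is $\beta$ at each constraint and at most $1$ at each variable. Choose such weights with minimal support. The support is a forest. Indeed, alternately raising and lowering the weights along a cycle preserves all sums, and can be continued until a weight vanishes. Root each component of the support at a constraint.

Working upwards from the leaves, define
\[
s(C):=1+\sum_{u\text{ child of }C}s(u),\qquad s(u):=\sum_{C\text{ attached child of }u}s(C),
\]
where a child $C$ of $u$ is called \emph{attached} if $\delta s(C)<w(C,u)$. Obtain $F$ by deleting the edge from each unattached child to its parent. Every variable has $\delta s(u)\le1$, so $s(C)\le1+r/\delta$ for all $C$. The top vertex of a component of $F$ is a constraint $C$, and the component has exactly $s(C)$ constraints.

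Now put new weights on $F$. Subtract $\delta s(C)$ on the edge from an attached $C$ to its parent, and add $\delta s(u)$ on the edge from a variable $u$ to its parent. The weights remain nonnegative, and the sum at a variable does not increase. The sum at a constraint $C$ gains $\delta(s(C)-1)$. It loses at most $\delta s(C)$, whether or not its parent edge was deleted. So it is at least $\beta-\delta$. Summing over $C\in T'$ gives the bound on $|V_F(T')|$.
\end{proof}

The lower bound rests on the next lemma, in which $T$ may have arbitrary cycles.

\begin{lemma}\label{Lem:Core}
Let $N\ge2$ and $\beta>r-\sigma_N+r/(N-1)$. Let $T$ be an instance and let $V(T)\cup B\subseteq W$. If $|V(T')\setminus B|\ge\beta|T'|$ for all $T'\subseteq T$, then some $p\in R_W$ supported on $T$ has head $W\setminus B$. In particular, this holds for every $\beta>r-\sigma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Lem:Forest} with $\delta=r/(N-1)$. Consider a component of $F$, with constraints $T_i$ and variables $O_i$. For every incidence $(C,u)$ with $C\in T_i$ that is not an edge of $F$, replace this occurrence of $u$ by a new variable. Let $B_i$ be the set of new variables and $T_i^\ast$ the resulting instance. Its incidence graph is the component with some leaves added. So $(T_i^\ast,B_i)$ is a rooted tree with at most $N$ constraints, and
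\[
\mu(T_i^\ast,B_i)\le r-\beta+\delta<\sigma_N .
\]
It is therefore inactive, and some $p_i^\ast$ supported on $T_i^\ast$ has head $O_i$.

In $p_i^\ast$, substitute for each new variable the variable that it replaced, and call the result $p_i\in R_W$. An assignment violating $T_i$ induces one violating $T_i^\ast$, so $p_i$ is supported on $T_i$. The substitution fixes $x_{O_i}$ and does not increase the degree of any other term, so $p_i$ still has head $O_i$. The $T_i$ partition $T$, and the $O_i$ are pairwise disjoint subsets of $W\setminus B$. Lemma~\ref{Lem:Product} gives $p$. For the last sentence of the lemma, take $N$ large and use $\sigma_N\ge\sigma$.
\end{proof}

\begin{corollary}\label{Cor:Compute}
For all $N\ge2$ we have $\sigma_N-r/(N-1)\le\sigma\le\sigma_N$.
\end{corollary}

\begin{proof}
If a rooted tree has density $\mu<\sigma_N-r/(N-1)$, then Lemma~\ref{Lem:Core} with $\beta=r-\mu$ shows that it is inactive.
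\end{proof}

Whether a rooted tree is active is a question of linear algebra over the prime field. So $\sigma$ depends only on $\Gamma$ and the characteristic, and it can be computed to any prescribed accuracy.

\subsection{Expansion and Essential Subinstances}\label{Sec:Essential}

An instance $\Phi$ on $[n]$ is \emph{$(L,\gamma)$-expanding} if $|V(T)|\ge\gamma|T|$ for all $T\subseteq\Phi$ with $|T|\le L$. In this subsection we fix such an instance and a number $\beta$ with $r-\sigma<\beta<\gamma$. Call $A\subseteq[n]$ \emph{small} if $|A|\le(\gamma-\beta)L/2$.

\begin{definition}
Let $A$ be small. Among the subinstances $T\subseteq\Phi$ with $|T|\le L$, consider those that minimize
\[
\psi_A(T):=|V(T)\setminus A|-\beta|T|,
\]
and let $T_A$ be one with the most constraints. We call $T_A$ the \textbf{essential subinstance} of $x_A$, and put $W_A:=A\cup V(T_A)$.
\end{definition}

\begin{lemma}\label{Lem:Essential}
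Let $A$ and $A'$ be small.
\begin{enumerate}
\item $|T_A|\le|A|/(\gamma-\beta)\le L/2$.
\item If $\emptyset\ne T'\subseteq\Phi\setminus T_A$ and $|T_A|+|T'|\le L$, then $|V(T')\setminus W_A|>\beta|T'|$.
\item If $A'\subseteq W_A$, then $T_{A'}\subseteq T_A$, and hence $W_{A'}\subseteq W_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from $0=\psi_A(\emptyset)\ge\psi_A(T_A)\ge(\gamma-\beta)|T_A|-|A|$. Part 2 restates the inequality $\psi_A(T_A\cup T')>\psi_A(T_A)$. For part 3, suppose that $T':=T_{A'}\setminus T_A$ is nonempty, and let $S:=T_{A'}\cap T_A$. Since $A'\cup V(S)\subseteq W_A$, parts 1 and 2 give
\[
\psi_{A'}(T_{A'})-\psi_{A'}(S)=|V(T')\setminus(A'\cup V(S))|-\beta|T'|\ge|V(T')\setminus W_A|-\beta|T'|>0 .
\]
This contradicts the choice of $T_{A'}$.
\end{proof}

For small $A$, let $\phi(x_A)$ be the normal form of $x_A$ modulo $\cI_{T_A}$, computed in $R_{W_A}$. For $T\subseteq\Phi$, let $\phi_T$ denote the normal form operator modulo $\cI_T$ in $R_{[n]}$.

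\begin{lemma}\label{Lem:Local}
If $A$ is small, $T_A\subseteq T\subseteq\Phi$ and $|T|\le L$, then $\phi(x_A)=\phi_T(x_A)$.
\end{lemma}

\begin{proof}
Since $x_A-\phi(x_A)\in\cI_T$, it suffices to show that each monomial $x_{A'}$ of $\phi(x_A)$ is irreducible modulo $\cI_T$. By Lemma~\ref{Lem:Dual}, some $p\in R_{W_A}$ supported on $T_A$ has $\LM(p)=x_{W_A\setminus A'}$. By part 2 of Lemma~\ref{Lem:Essential}, we may apply Lemma~\ref{Lem:Core} to $T\setminus T_A$ with $B=W_A$. It gives $p'\in R_{[n]}$ supported on $T\setminus T_A$ with head $[n]\setminus W_A$.

The product $pp'$ is supported on $T$. It differs from $p\,x_{[n]\setminus W_A}$ by terms of degree less than $n-|A'|$. By \eqref{Eq:Order}, its leading monomial is $x_{[n]\setminus A'}$. So $pp'$ is a dual certificate for $x_{A'}$, and Lemma~\ref{Lem:Dual} completes the proof.
\end{proof}

\section{Active Trees and Nullstellensatz Certificates}\label{Sec:Upper}

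This section prepares the upper bound. Fix an active rooted tree $(T,B)$ of density $\mu$ with $v$ variables, and a polynomial $f\in\cI_T$ of degree $|B|$ that contains $x_B$. The positive constants $c,c_1,c_2$ below depend only on $(T,B)$. Let $j\le n/5$ be an integer that is sufficiently large in terms of $(T,B)$. Note that
\begin{equation}\label{Eq:Ratio}
\binom{n}{k-1}\le\frac14\binom nk\qquad\text{for }1\le k\le j .
\end{equation}
Let $M\subseteq R_{[n]}$ be the space of polynomials of degree at most $j$, and let $\nu:=\dim M$. The symmetric group $S_n$ acts on $M$ by permuting variables. For an instance $\Psi$ on $[n]$, define the subspace
\[
U(\Psi):=M\cap\Bigl\{\sum_{C\in\Psi}g_Cq_C:\ \deg g_C\le j+v\Bigr\}.
\]
We will use the fact that the dimension of a subspace equals the number of distinct leading monomials of its elements.

\begin{lemma}\label{Lem:Most}
Let $\Psi$ contain each possible constraint on $[n]$ independently with probability $\pi\ge\pi_0:=(n/j)^{\mu-1}n^{1-r}$. Then $\E\dim(M/U(\Psi))\le e^{-cj}\nu$.
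\end{lemma}

\begin{proof}
By monotonicity we may take $\pi=\pi_0$. Let $X:=[\lfloor n/2\rfloor]$. Call $A\subseteq[n]$ with $|A|\le j$ \emph{typical} if $|A\cap X|\ge j/4$. All but $e^{-\Omega(j)}\nu$ of the sets of size at most $j$ are typical. Indeed, \eqref{Eq:Ratio} bounds the number of sets of size below $3j/4$, and Hoeffding's bound for the hypergeometric distribution handles each larger size. So it suffices to show that, for typical $A$, the monomial $x_A$ leads an element of $U(\Psi)$ with probability $1-e^{-\Omega(j)}$.

Choose pairwise disjoint sets $Z_u$, $u\in V(T)$, as follows. For $u\in B$ take $Z_u\subseteq A\cap X$ of size $\lfloor j/4v\rfloor$. For $u\notin B$ take $Z_u\subseteq[n]\setminus X$ of size $\lfloor n/2v\rfloor$. Each map $\iota$ with $\iota(u)\in Z_u$ for all $u$ defines a copy $\iota(T)$ of $T$ and a copy $\iota(f)$ of $f$. The elements of $\iota(B)$ are the least indices in the copy, so $\LM(\iota(f))=x_{\iota(B)}$. If $\iota(T)\subseteq\Psi$, then $x_{A\setminus\iota(B)}\,\iota(f)$ lies in $U(\Psi)$, and by \eqref{Eq:Order} its leading monomial is $x_A$.

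It remains to find a copy in $\Psi$. For nonempty $T'\subseteq T$ put
\[
\lambda(T'):=\pi_0^{|T'|}\prod_{u\in V(T')}|Z_u| .
\]
If $T'$ is connected, with $k$ constraints and $b$ variables in $B$, then \eqref{Eq:Density} gives
\[
\lambda(T')\ge c_1\pi_0^k\,j^b\,n^{(r-1)k+1-b}=c_1\,j\,(n/j)^{(\mu-1)k+1-b}\ge c_1j .
\]
Since $\lambda$ is multiplicative over components and $c_1j\ge1$, the bound $\lambda(T')\ge c_1j$ holds for all nonempty $T'$.

Janson's inequality \cite[Theorem 2.14]{JLR00} says that no copy is present with probability at most $\exp(-\lambda(T)^2/2\Lambda)$. Here $\Lambda$ is the sum, over ordered pairs of not necessarily distinct copies that share a constraint, of the probability that both are present. The $Z_u$ are disjoint, and different constraints of $T$ have different variable sets. So two copies share precisely the images of those constraints on whose variables the two maps agree. Grouping the pairs by this set of constraints gives
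\[
\Lambda\le\sum_{\emptyset\ne T'\subseteq T}\frac{\lambda(T)^2}{\lambda(T')}\le\frac{2^{|T|}\lambda(T)^2}{c_1j}.
\]
Hence no copy is present with probability at most $e^{-c_2j}$.
\end{proof}

Next we show that a few independent samples of $U(\Psi)$ span a large subspace that does not depend on the samples. The extremal choice in the proof is the one used to construct Harder--Narasimhan filtrations \cite{HN75}.

\begin{lemma}\label{Lem:Symmetry}
Let $U$ be a random subspace of $M$ that takes finitely many values and has an $S_n$-invariant distribution. Suppose that $\E\dim(M/U)\le\eta\nu$, where $\eta>0$. Then there is an $S_n$-invariant subspace $M_0$ with $\dim M_0\ge\nu/2$ such that, for independent copies $U_1,\dots,U_\ell$ of $U$,
\[
\Pr[M_0\not\subseteq U_1+\dots+U_\ell]\le(2\eta)^\ell\nu .
\]
\end{lemma}

\begin{proof}
For a subspace $Y\subseteq M$ put
\[
H(Y):=\E\,[\dim(Y+U)-\dim U]-2\eta\dim Y .
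\]
This function is $S_n$-invariant and takes finitely many values. It is submodular,
\[
H(Y+Y')+H(Y\cap Y')\le H(Y)+H(Y'),
\]
because $(Y\cap Y')+U\subseteq(Y+U)\cap(Y'+U)$. So a sum of minimizers of $H$ is a minimizer. There is thus a unique largest minimizer $M_0$, and it is invariant. From $-2\eta\dim M_0\le H(M_0)\le H(M)\le-\eta\nu$ we get $\dim M_0\ge\nu/2$.

For $Y\subseteq M_0$, the inequality $H(M_0)\le H(Y)$ gives
\[
\E\dim\frac{M_0}{M_0\cap(Y+U)}=\E\,[\dim(M_0+U)-\dim(Y+U)]\le2\eta\dim(M_0/Y).
\]
Put $Y_0:=0$ and $Y_i:=M_0\cap(Y_{i-1}+U_i)$. By independence, $\E\dim(M_0/Y_\ell)\le(2\eta)^\ell\nu$. Since $Y_\ell\subseteq U_1+\dots+U_\ell$, Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{Lem:Differences}
Let $M_0\subseteq M$ be an $S_n$-invariant subspace with $\dim M_0\ge\nu/2$. Then there is $0\le k\le j$ such that $\prod_{i=1}^k(x_{a_i}-x_{b_i})\in M_0$ for all distinct $a_1,b_1,\dots,a_k,b_k\in[n]$.
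\end{lemma}

\begin{proof}
Call $A$ a \emph{ballot set} if $|A\cap[i]|\le i/2$ for all $i\in[n]$. By the reflection principle, for $1\le k\le j$ exactly $\binom n{k-1}$ sets of size $k$ are not ballot sets. By \eqref{Eq:Ratio}, these numbers sum to at most $\nu/4$. So some $g\in M_0$ has leading term $x_A$ for a ballot set $A=\{a_1,\dots,a_k\}$. The ballot condition allows us to choose greedily distinct $b_i\notin A$ with $b_i<a_i$.

Let $\tau_i$ be the transposition of $a_i$ and $b_i$, and put $g':=(1-\tau_1)\cdots(1-\tau_k)g\in M_0$. Applying $1-\tau_i$ to a multilinear polynomial gives $x_{a_i}-x_{b_i}$ times a polynomial free of these two variables. As $\deg g'\le k$, it follows that $g'=\alpha\prod_i(x_{a_i}-x_{b_i})$, where $\alpha$ is the coefficient of $x_A$ in $g'$. Every nonempty product of distinct $\tau_i$ takes $x_A$ to a larger monomial, which $g$ does not contain. Hence $\alpha=1$. Invariance gives all other choices of indices.
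\end{proof}

\section{Main Theorem}

We first patch the local normal forms together. This gives a lower bound for every sufficiently expanding instance, random or not.

\begin{theorem}\label{Thm:Expander}
Let $\Phi$ be an $(L,r-\sigma+\xi)$-expanding instance, where $L\ge2$ and $\xi>0$. If $D\ge r$ is an integer with $D+1<\xi L/2$, then $\Phi$ has no PC refutation of degree at most $D$.
\end{theorem}

\begin{proof}
Put $\gamma:=r-\sigma+\xi$. Choose $\beta>r-\sigma$ so close to $r-\sigma$ that all sets of size at most $D+1$ are small. Extend the map $\phi$ of Section~\ref{Sec:Essential} linearly to the polynomials of degree at most $D+1$. It does not increase degree. Since $T_\emptyset=\emptyset$, property (R1) holds.

For (R2), let $A:=V(C)$ and $T:=T_A\cup\{C\}$, so that $|T|\le L$. Each monomial $x_{A'}$ of $q_C$ has $T_{A'}\subseteq T$ by Lemma~\ref{Lem:Essential}. Lemma~\ref{Lem:Local} gives $\phi(q_C)=\phi_T(q_C)=0$.

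For (R3), let $T:=T_{A\cup\{u\}}$. Lemma~\ref{Lem:Essential} gives $T_A\subseteq T$ and $W_A\subseteq W_{A\cup\{u\}}$. So each monomial $x_{A'}$ of $x_u\phi(x_A)$ has $|A'|\le D+1$ and $A'\subseteq W_{A\cup\{u\}}$, and therefore $T_{A'}\subseteq T$. Using Lemma~\ref{Lem:Local} and $x_A-\phi(x_A)\in\cI_T$, we obtain
\[
\phi(x_u\phi(x_A))=\phi_T(x_u\phi(x_A))=\phi_T(x_ux_A)=\phi(x_ux_A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The bounds on $\sigma$ are in Lemma~\ref{Lem:Range}. By taking $c_0$ large, we may assume that $D$ and $n/D$ exceed any constant that depends only on $\K$, $\Gamma$ and $\eps$.

\medskip\noindent\emph{Part (a).} Decreasing $\eps$ strengthens the statement, so assume that $\eps\le\sigma-1$. Put $\theta:=\sigma-\eps/2$ and $L:=10D/\eps$. By Theorem~\ref{Thm:Expander} with $\xi=\eps/2$, it suffices to show that $\Phi_{n,m}$ is $(L,r-\theta)$-expanding with high probability. This event depends only on the tuples.

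Fix $k\le L$ constraints and reveal their $rk$ variables one at a time. Each repeats an earlier variable with conditional probability at most $2rk/n\le1$. If the constraints have fewer than $(r-\theta)k$ variables, there are more than $\theta k$ repeats. So some $k$ constraints violate expansion with probability at most
\[
\binom mk2^{rk}\Bigl(\frac{2rk}n\Bigr)^{\theta k}\le\Bigl[\,3\cdot2^r(2r)^\theta\cdot\frac mk\Bigl(\frac kn\Bigr)^\theta\,\Bigr]^k .
\]
The hypothesis on $m$ gives
\[
\frac mk\Bigl(\frac kn\Bigr)^\theta\le\Bigl(\frac kD\Bigr)^{\theta-1}\Bigl(\frac Dn\Bigr)^{\eps/2}\le\Bigl(\frac{10}\eps\Bigr)^{\sigma-1-\eps}\Bigl(\frac kn\Bigr)^{\eps/2}.
\]
Since $k/n\le10/(\eps c_0)$, the bracket is at most $1/2$ for all $k\le L$. For each fixed $k$ it tends to zero. Hence the sum over $1\le k\le L$ tends to zero.

\medskip\noindent\emph{Part (b).} Fix an active rooted tree of density $\mu\le\sigma+\eps/2$. Put $j:=\lfloor D/(2r+2)\rfloor$ and use the notation of Section~\ref{Sec:Upper}. Let $\eta:=e^{-cj}$ and $\ell:=\lceil(4/c)\ln(en/j)\rceil$. Since $2\eta\le e^{-cj/2}$ and $n\le\nu\le(en/j)^j$, we have $(2\eta)^\ell\nu\le1/n$. Since $j=\Theta(D)$ and $\ell=O(\log(n/D))$, the hypothesis on $m$ gives
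\begin{equation}\label{Eq:Enough}
m\ge D\,(n/D)^{\mu+\eps/2}\ge8\ell\,|\Gamma|\,j\,(n/j)^\mu=8\ell\,|\Gamma|\,n^r\pi_0 .
\end{equation}
In particular $m\ge8|\Gamma|j$, and $m\to\infty$.

View $\Phi_{n,m}$ as the first $m$ terms of an infinite sequence of independent constraints. Let $m'$ be an independent Poisson variable of mean $m/2$, so that $m'\le m$ with high probability. Distribute the first $m'$ constraints independently and uniformly among $\ell$ batches $\Psi_1,\dots,\Psi_\ell$. The batches are independent. There are at most $|\Gamma|n^r$ possible constraints, and each batch contains each of them independently with a common probability
\[
\pi\ge1-\exp\Bigl(-\frac m{2\ell|\Gamma|n^r}\Bigr)\ge\min\Bigl\{\frac12,\frac m{4\ell|\Gamma|n^r}\Bigr\}\ge\pi_0 .
\]
The last step uses \eqref{Eq:Enough} and $\pi_0=j^{1-r}(j/n)^{r-\mu}\le1/2$.

Apply Lemmas~\ref{Lem:Most}, \ref{Lem:Symmetry} and \ref{Lem:Differences} with $U_i=U(\Psi_i)$. They give $k\le j$ such that, with high probability,
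\begin{equation}\label{Eq:Derived}
\prod_{i=1}^k(x_{a_i}-x_{b_i})\in U(\Phi_{n,m})\qquad\text{for all distinct }a_1,b_1,\dots,a_k,b_k .
\end{equation}

These polynomials force an assignment to be almost constant, which a few further constraints rule out. We claim that, with high probability, $\Phi_{n,m}$ has $2j$ constraints with pairwise disjoint variable sets, of which $j$ are violated by the all-zero assignment and the other $j$ by the all-one assignment. Scan the constraints and select them greedily. Until we have $2j$, the next constraint has a suitable relation and avoids the variables already used with probability at least $1/(2|\Gamma|)$, because $2jr^2/n\le1/2$. As $m\ge8|\Gamma|j$ and $m\to\infty$, the claim follows from Chernoff's bound.

Let $W$ be the set of the $2jr$ variables of these constraints. Every $z\in\{0,1\}^W$ either violates one of them, or has at least $j$ ones and at least $j$ zeros. In both cases there is $g_z\in R_W$ with $g_z(z)=1$ which is either some $q_C$ or a product from \eqref{Eq:Derived}. Then
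\[
1=\sum_{z\in\{0,1\}^W}\mathbf 1_z\,g_z .
\]
Expanding each product according to the definition of $U(\Phi_{n,m})$ gives a Nullstellensatz certificate of degree at most $2jr+(j+v)+r\le(2r+2)j\le D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:PRG}]
The statement that $y$ is an output is an instance over $\Gamma_h$ whose relations are selected by $y$. For uniform $y$ it is distributed as $\Phi_{n,m}$. If $1<s<t-1$, then $\sigma\ge t-1>1$, and Theorem~\ref{Thm:Main}(a) gives the degree bound in part 1 for all $y$ at once. Impagliazzo, Pudl\'ak and Sgall \cite{IPS99} proved that, if Boolean equations of degree at most $r$ in $n$ variables require PC degree $D\ge r$, then every refutation contains $\exp(\Omega((D-r)^2/n))$ monomials. For $1<s<t/2$ our degree bound is $n^{1/2+\Omega(1)}$, which gives the size bound. Parts 2 and 3 follow from Claim~\ref{Cl:Examples}, formula \eqref{Eq:Tradeoff}, and Theorem~\ref{Thm:Main}(b) with constant $D$.
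\end{proof}

\section{Concluding Remarks}

We have shown that a single exponent, read off from the ideals of trees, governs the degree of algebraic refutations of random Boolean constraints. Inactive trees supply dual certificates that can be patched together, and an active tree supplies a refutation. Several questions remain.

Corollary~\ref{Cor:Compute} approximates $\sigma$ but gives no closed formula. In all of our examples $2\sigma$ is an integer.

\begin{openproblem}
Is $\sigma_\K(\Gamma)$ always rational, and can it be computed exactly?
\end{openproblem}

Theorem~\ref{Thm:Main} concerns degree. Through \cite{IPS99} it gives size lower bounds only for $m\le n^{(\sigma+1)/2-\eps}$.

\begin{openproblem}
If $\sigma>1$, do PC refutations of $\Phi_{n,m}$ need superpolynomially many monomials for all $m\le n^{\sigma-\eps}$?
\end{openproblem}

Finally, Lemma~\ref{Lem:Dual} uses the Boolean domain, where a monomial is determined by its set of variables. An extension to larger domains would include the coloring ideals of \cite{RT22,CdRNPR23}.

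\begin{openproblem}
Does Theorem~\ref{Thm:Main} have an analogue over every finite domain, and is the exponent still determined by trees?
\end{openproblem}

\appendix
\section{Proof of Claim \ref{Cl:Examples}}\label{App}

\paragraph{Majority.}
A nonzero polynomial of degree less than $k$ is nonzero at the indicator vector of one of its inclusion-minimal monomials. So it does not vanish on all points of weight less than $k$. By symmetry, it does not vanish on all points of weight at least $k$. On the other hand, a constraint $\MAJ=0$ implies the negative clause on any $k$ of its variables, and a constraint $\MAJ=1$ implies the positive one. Hence $t=k$.

Take a path of $N$ constraints of alternating types, in which consecutive constraints share one variable. In each constraint choose $k$ variables, including the shared ones. Resolving the $N$ corresponding clauses gives a clause on the set $B$ of the $(k-2)N+2$ chosen variables that are not shared. Its polynomial has degree $|B|$ and contains $x_B$, so this rooted tree is active. A proper subpath of $N'$ constraints has at most $(k-2)N'+1$ variables in $B$. By \eqref{Eq:Density} the density is $k-1+1/N$. With Lemma~\ref{Lem:Range}, this gives $\sigma=k-1$.

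\paragraph{XOR-MAJ.}
A nonzero polynomial that vanishes on $h^{-1}(b)$ remains nonzero after some assignment to the $z_i$. By the previous case it has degree at least $k$. The nonzero polynomial $\prod_{i=1}^k(y_i+z_1+\dots+z_a+b)$ vanishes on $h^{-1}(b)$. So $t=k$, and it remains to prove that $\sigma\ge k$.

Flipping one $z_i$ together with all the $y_i$ preserves $h$. Thus, for each coordinate $u$, both relations are invariant under translation by some $w\in\F_2^r$ with $w_u=1$. We prove by induction on $|T|$ that, if the incidence graph of $T$ is a tree, then
\begin{quote}
$(\ast)$ every $f\in\cI_T$ is a sum of products $g\,f_C$, where $C\in T$, the nonzero polynomial $f_C\in R_{V(C)}$ vanishes on the solutions of $C$, and $\deg g+\deg f_C\le\deg f$.
\end{quote}
This is trivial for one constraint. Otherwise $T=T'\cup\{C\}$, where $T'$ is a tree that shares exactly one variable $u$ with $C$. With $w$ as above, introduce the coordinates $x_i':=x_i+w_ix_u$ for $i\in V(C)\setminus\{u\}$. This invertible $\F_2$-linear change preserves degrees. It turns $C$ into a condition $x'\in P'$ on the new coordinates alone. So the solution set of $T$ becomes the product of the solution set of $T'$ with $P'$.

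Write $f$ as a combination of products $g_1g_2$ of degree at most $\deg f$, where $g_1$ is a monomial in the variables of $T'$ and $g_2$ is a monomial in $x'$. Let $\bar g_1$ and $\bar g_2$ be their normal forms modulo the vanishing ideals of the two factors. Then
\[
g_1g_2=(g_1-\bar g_1)\,g_2+\bar g_1\,(g_2-\bar g_2)+\bar g_1\bar g_2 .
\]
The combination of the terms $\bar g_1\bar g_2$ vanishes on the product set. Products of irreducible monomials are linearly independent on that set, so this combination is zero. The induction hypothesis applies to $g_1-\bar g_1$. The polynomial $g_2-\bar g_2$ lies in $R_{V(C)}$ and vanishes on the solutions of $C$. This proves $(\ast)$.

Now let $(T,B)$ be active. By $(\ast)$, some product $gf_C$ with $\deg g+\deg f_C\le|B|$ contains $x_B$. Then $x_B$ is divisible by a monomial of $f_C$ of degree $\deg f_C\ge k$. So $|V(C)\cap B|\ge k$, and hence $\mu(T,B)\ge k$.

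\paragraph{Parity.}
Put $\chi_A:=\prod_{u\in A}(1-2x_u)$. A polynomial of degree $|B|$ contains $x_B$ exactly when its expansion in the basis $(\chi_A)_A$ involves $\chi_B$. For $T'\subseteq T$, let $\partial T'$ be the set of variables that occur an odd number of times in $T'$. A tree $T$ is satisfiable. On its solutions, $\chi_A$ and $\chi_B$ are proportional exactly when $A\triangle B=\partial T'$ for some $T'\subseteq T$, and pairwise nonproportional characters are linearly independent. Therefore $(T,B)$ is active exactly when some $T'$ with $\partial T'\ne\emptyset$ has $|\partial T'\cap B|\ge|\partial T'\setminus B|$.

Given such a $T'$, let $n_1$ and $n_2$ count the variables outside $B$ that occur in $T'$ exactly once and at least twice, respectively. Then $n_1\le|\partial T'\cap B|$, so
\[
r|T'|\ge|\partial T'\cap B|+n_1+2n_2\ge2\,|V(T')\setminus B| .
\]
Thus $\sigma\ge r/2$. For even $r$, density $r/2$ is attained by one constraint with half of its variables in $B$. For odd $r$, it is attained by two constraints sharing one variable, with $(r-1)/2$ other variables of each in $B$. \qed

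\end{document}
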